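\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumerate}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Ground states of the subquadratic Choquard equations]
{Uniqueness and nondegeneracy of ground states \\ to the subquadratic Choquard equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear Choquard equation
\[
-\Delta u+u=(I_\alpha*|u|^p)|u|^{p-2}u \quad\text{in }\R^N,
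\]
where $I_\alpha$ is the Riesz potential. For every $N\ge1$, every $\alpha\in(0,N)$ and every $p<2$ in the existence range, we prove that the ground state is unique and nondegenerate. If $\alpha\ge2$, it is the only positive solution up to translations. Combined with a recent theorem of Fan, Li and Zhang for $p\ge2$, this gives uniqueness and nondegeneracy of the ground state in the whole existence range.
\end{abstract}

\maketitle

\section{Introduction}
Let $N\ge1$, $\alpha\in(0,N)$ and $p>1$. This paper deals with the nonlinear Choquard equation
\begin{equation}\label{main-eq}
-\Delta u+u=(I_\alpha*|u|^p)|u|^{p-2}u \quad\text{in }\R^N,\qquad u\in H^1(\R^N),
\end{equation}
in which
\[
I_\alpha(x)=A_\alpha|x|^{\alpha-N},\qquad A_\alpha=\frac{\Gamma(\frac{N-\alpha}{2})}{\Gamma(\frac\alpha2)\pi^{N/2}2^\alpha}.
\]
The case $(N,\alpha,p)=(3,2,2)$ comes from Pekar's polaron model and from Choquard's model of a one-component plasma; see the survey \cite{MV17}. A \emph{ground state} is a nontrivial solution whose energy
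\[
J_\alpha(u)=\frac12\int_{\R^N}|\nabla u|^2+u^2\,dx-\frac1{2p}\int_{\R^N}(I_\alpha*|u|^p)|u|^p\,dx
\]
is least among all nontrivial solutions. Moroz and Van Schaftingen \cite{MV13} constructed ground states in the optimal range
\begin{equation}\label{range}
p>1+\frac\alpha N,\qquad (N-2)p<N+\alpha .
\end{equation}
The linearized operator at a positive solution $u$ is
\[
L\phi=-\Delta\phi+\phi-(p-1)(I_\alpha*u^p)u^{p-2}\phi-p\,u^{p-1}I_\alpha*(u^{p-1}\phi).
\]
It is a bounded perturbation of $-\Delta$ on $L^2(\R^N)$ even if $p<2$ (Lemma \ref{basic}). We call $u$ \emph{nondegenerate} if the kernel of $L$ in $L^2(\R^N)$ is spanned by $\partial_{x_1}u,\dots,\partial_{x_N}u$. The \emph{Morse index} of $u$ is the largest dimension of a subspace on which the quadratic form of $L$ is negative definite.

For $(N,\alpha,p)=(3,2,2)$, uniqueness of the ground state is due to Lieb \cite{L}, and nondegeneracy to Lenzmann \cite{Lenzmann} and Wei--Winter \cite{WW}. Xiang \cite{Xiang} perturbed these results to $p$ slightly above $2$. For $N\ge3$, Seok \cite{Seok} obtained both properties when $2\le p<\frac N{N-2}$ and $\alpha$ is close to $0$, and when $2<p<\frac{2N}{N-2}$ and $\alpha$ is close to $N$. His uniqueness argument near $\alpha=0$ is also stated for $p<2$.

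Two recent papers go beyond perturbation. Fan, Li and Zhang \cite{FLZ} prove that the positive solution is unique and nondegenerate whenever \eqref{range} holds and $p\ge2$. Xia, Zhang and Zhang \cite{XZZ} prove the same for $N\ge3$ if either $\alpha=2$, or $\alpha>2$ and $p\ge2$. These works leave open the case $p<2$, $\alpha\ne2$. Note that if $N\ge\alpha+4$, then every exponent in \eqref{range} is below $2$.

Our main result covers all ground states with $p<2$.

\begin{thm}[Uniqueness and nondegeneracy]\label{thm1}
Let $N\ge1$, $\alpha\in(0,N)$, and let $p<2$ satisfy \eqref{range}. Then \eqref{main-eq} has exactly one positive radial ground state $U$, and every ground state equals $\pm U(\cdot-x_0)$ for some $x_0\in\R^N$. The solution $U$ is nondegenerate and has Morse index one. Moreover, every positive solution of Morse index one is a translate of $U$.
\end{thm}

For $\alpha\ge2$ no assumption on the energy or on the Morse index is needed. This settles the case $\alpha>2$, $p<2$ left open in \cite{XZZ}.

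\begin{thm}\label{thm2}
In the setting of Theorem \ref{thm1}, let $\alpha\ge2$. Then every positive solution of \eqref{main-eq} is a translate of $U$.
\end{thm}

Theorem \ref{thm1} and the result for $p\ge2$ quoted above \cite[Theorems 1.2 and 1.3]{FLZ} give the following.

\begin{cor}
For all $N\ge1$, $\alpha\in(0,N)$ and $p$ satisfying \eqref{range}, the ground state of \eqref{main-eq} is unique up to sign and translations, and it is nondegenerate.
\end{cor}

\begin{remark}
When $\alpha<2$ and $p<2$, we do not exclude positive solutions of Morse index at least two. Such solutions cannot be ground states.
\end{remark}

For $p\ge2$, the proofs in \cite{FLZ,XZZ} use two monotonicity properties. The potential $W=(I_\alpha*u^p)u^{p-2}$ is radially decreasing, and a suitable second radial eigenfunction, divided by $u$, is monotone. For $p<2$ the first property is lost, and \cite{XZZ} compensates for this by using the Poisson equation, which forces $\alpha=2$. Our substitute works for every $\alpha$.

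\begin{thm}[Logarithmic convexity]\label{thm3}
In the setting of Theorem \ref{thm1}, let $u$ be a positive, radial, nonincreasing solution of \eqref{main-eq}. Then $\log u$ is a convex function of $|x|^2$. Equivalently, $-u'(r)/(ru(r))$ is nonincreasing.
\end{thm}

When $\alpha\ge2$, the second property follows from the total positivity of the radial Riesz kernel, as observed in \cite{XZZ}. When $\alpha<2$ the kernel is not totally positive. We prove instead an oscillation result (Lemma \ref{oscillation}): the second eigenfunction, divided by $u$, changes sign once and is decreasing up to its zero. By Theorem \ref{thm3}, this weaker information is enough.

Theorem \ref{thm3} and Lemma \ref{oscillation} are the main new ingredients. The general scheme, from oscillation to nondegeneracy and then to uniqueness by continuation, is that of Frank--Lenzmann \cite{FL} and Frank--Lenzmann--Silvestre \cite{FLS} for the fractional Schr\"odinger equation. The idea of proving an oscillation theorem by deformation to a local problem also comes from \cite{FLS}. The pairing of a monotone eigenfunction with the dilation mode is taken from \cite{FLZ,XZZ}, and our continuation ends at the limit $\alpha\to0$ studied in \cite{Seok}.

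Section 2 contains known results and preliminary estimates. In Section 3 we prove Theorem \ref{thm3} and derive two sign lemmas from it. Section 4 treats the second variation on radial functions. Uniqueness is proved in Section 5 and nondegeneracy in Section 6.

\section{Auxiliary results}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $H^1=H^1(\R^N)$, and $H^1_r$ for its radial subspace. Radial functions are identified with functions of $r=|x|$. We put $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=\infty$ otherwise. Let
\[
\Pi=\Big\{(\alpha,p)~\Big|~0\le\alpha<N,\ \ 1+\frac\alpha N<p<2,\ \ (N-2)p<N+\alpha\Big\},\qquad \Pi_+=\Pi\cap\{\alpha>0\}.
\]
Both sets are convex. We set $I_0*f=f$ and $D_\alpha(f,g)=\int_{\R^N}(I_\alpha*f)g\,dx$. Unless stated otherwise, $(\alpha,p)\in\Pi_+$. A \emph{profile} is a positive, radial, nonincreasing solution of \eqref{main-eq}.

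We use three known results.

\begin{prop}[\cite{MV13}]\label{known}
Every positive solution of \eqref{main-eq} belongs to $L^1\cap L^\infty\cap C^\infty$. Ground states exist, and they maximize $D_\alpha(|v|^p,|v|^p)/\|v\|^{2p}$ over $H^1\setminus\{0\}$. Up to sign and translation, every ground state is a profile.
\end{prop}

\begin{prop}[{\cite[Theorem 1.1]{FLZ}; see also \cite{XZZ} for $N\ge3$}]\label{symmetry}
Every positive solution of \eqref{main-eq} is a translate of a profile.
\end{prop}

\begin{prop}[{\cite{K}, \cite[Lemma 2.1]{CGNT}}]\label{kwong}
If $(0,p)\in\Pi$, then $-\Delta u+u=u^{2p-1}$ has exactly one positive solution $u\in H^1_r$, and $-\Delta+1-(2p-1)u^{2p-2}$ has trivial kernel in $H^1_r$.
\end{prop}

Proposition \ref{symmetry} is not needed for our statements about ground states.

The next lemma handles all passages to the limit. We write $f_j\rightsquigarrow f$ if $f_j\to f$ in $L^s(\R^N)$ for all $s$ in a neighborhood of $2N/(N+\alpha)$.

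\begin{lemma}\label{convergence}
Let $(\alpha_j,p_j)\to(\alpha,p)$ in $\Pi$.
\begin{enumerate}[$(i)$]
\item If $f_j\rightsquigarrow f$ and $g_j\rightsquigarrow g$, then $D_{\alpha_j}(f_j,g_j)\to D_\alpha(f,g)$.
\item Let $z_j\ge0$ be radial, nonincreasing and bounded in $H^1$, and let $\phi_j$ be bounded in $L^q$ for each $q\in(2,2^*)$. If $|a_j|\le Cz_j^{p_j-1}$, and $a_j\to a$, $\phi_j\to\phi$ almost everywhere, then $a_j\phi_j\rightsquigarrow a\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sharp Hardy--Littlewood--Sobolev inequality \cite[Theorem 4.3]{LL} reads
\[
|D_\alpha(f,g)|\le \frac{\Gamma(\frac{N-\alpha}2)}{2^\alpha\pi^{\alpha/2}\Gamma(\frac{N+\alpha}2)}\left(\frac{\Gamma(N)}{\Gamma(N/2)}\right)^{\alpha/N}\|f\|_{L^{\frac{2N}{N+\alpha}}}\|g\|_{L^{\frac{2N}{N+\alpha}}},
\]
and the constant is locally bounded for $\alpha\in[0,N)$. So it suffices to check $(i)$ for fixed $f,g\in C_c^\infty$. In that case it follows from $D_\alpha(f,g)=\int|\xi|^{-\alpha}\hat f\,\overline{\hat g}\,d\xi$.

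For $s$ near $2N/(N+\alpha)$ we can choose $2<q_1<ps<q_2<2^*$. Since $z_j\le Cr^{-N/2}$, the sequence $z_j$ is precompact in $L^{q_1}\cap L^{q_2}$. Dominated convergence along subsequences gives $a_j\to a$ in $L^{ps/(p-1)}$. The sequence $\phi_j$ is bounded in $L^{ps}$ and converges in $L^{ps}_{\rm loc}$. H\"older's inequality now gives $(ii)$.
\end{proof}

For radial $f$ one has $(I_\alpha*f)(r)=\int_{\R^N}K(r,|y|)f(y)\,dy$, where $K$ is the spherical mean of the Riesz kernel. It is symmetric, and for $r<s$ it is given by the classical formula
\begin{equation}\label{kernel}
K(r,s)=A_\alpha s^{\alpha-N}h(r/s),\qquad h(x)={}_2F_1\Big(\frac{N-\alpha}2,\,1-\frac\alpha2;\,\frac N2;\,x^2\Big).
\end{equation}

\begin{lemma}\label{kernel-lemma}
\begin{enumerate}[$(i)$]
\item Let $\alpha\ge2$. If $0<r_1<r_2$ and $0<s_1<s_2$, then
\[
K(r_1,s_1)K(r_2,s_2)\ge K(r_1,s_2)K(r_2,s_1).
\]
\item Let $\alpha<2$. Then $K$ is strictly increasing in its smaller variable and strictly decreasing in its larger variable. For some $c>0$,
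\begin{equation}\label{kernel-growth}
K(r,s)-K(t,s)\ge c\,s^{\alpha-N-2}(r^2-t^2)\qquad\text{if }0\le t<r<s.
\end{equation}
If $0<s_0<s_1<r<s_2$, then
\begin{equation}\label{four-point}
\begin{aligned}
K(s_0,r)K(s_1,s_2)&<K(s_0,s_1)K(r,s_2),\\
K(s_0,r)K(s_1,s_2)&\le K(s_0,s_2)K(s_1,r).
\end{aligned}
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Euler's integral for ${}_2F_1$ turns \eqref{kernel} into
\[
K(r,s)=C(rs)^{2-N}\int_0^\infty z^{\frac{N-\alpha}2-1}k(r^2-z)k(s^2-z)\,dz,\qquad k(x)=x^{\frac\alpha2-1}\one_{\{x>0\}}.
\]
If $\alpha\ge2$, then $k$ is log-concave, so $\det\big(k(x_i-z_j)\big)_{i,j=1,2}\ge0$ whenever $x_1<x_2$ and $z_1<z_2$. The Cauchy--Binet formula gives $(i)$.

If $\alpha<2$, then $h(x)=\sum_{n\ge0}h_nx^{2n}$ with all $h_n>0$. This gives the monotonicity, \eqref{kernel-growth} and the first line of \eqref{four-point}. It also shows that $\log h(e^y)$ is convex in $y<0$. The numbers $s_0/r$ and $s_1/s_2$ lie between $s_0/s_2$ and $s_1/r$, and the two pairs have the same product. Hence $h(s_0/r)h(s_1/s_2)\le h(s_0/s_2)h(s_1/r)$, which is the second line.
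\end{proof}

To a profile $u$ we associate
\[
\rho=u^p,\qquad V=I_\alpha*\rho,\qquad W=Vu^{p-2},\qquad d\nu=V\rho\,dx=Wu^2\,dx,
\]
so that $-\Delta u+u=Wu$. We also define the symmetric forms
\[
\cB(\phi,\psi)=\langle\phi,\psi\rangle-(p-1)\int_{\R^N}W\phi\psi\,dx,\qquad
\cC(\phi,\psi)=D_\alpha(u^{p-1}\phi,u^{p-1}\psi).
\]
The form of $L$ is $\cQ=\cB-p\,\cC$. We abbreviate $\cQ(\phi)=\cQ(\phi,\phi)$, and likewise for other forms.

\begin{lemma}\label{basic}
Let $u$ be a profile.
\begin{enumerate}[$(i)$]
\item We have $u\le C(1+r)^{-N}$. The function $V$ is smooth, nonincreasing and comparable to $(1+r)^{\alpha-N}$, and $W$ is bounded.
\item We have $0<-u'/u\le1+(N-1)/r$ for $r>0$, and $|\nabla u|+|\nabla^2u|\le Cu$.
\item For every $\phi=uw\in H^1$,
\begin{equation}\label{gsr}
\|\phi\|^2=\int_{\R^N}u^2|\nabla w|^2dx+\int_{\R^N}w^2d\nu,\qquad
0\le\cC(\phi)\le\int_{\R^N}W\phi^2dx\le\|\phi\|^2.
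\end{equation}
The operator $L+\Delta$ is bounded on $L^2$, and $Lu=-(2p-2)Wu$, $L\partial_{x_i}u=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bound on $u$ holds because $u$ is bounded, integrable and nonincreasing. The function $V$ is a convolution of symmetric decreasing functions, and it is smooth by the equation. Its lower bound is clear. For the upper bound, split the integral at $|x-y|=|x|/2$.

For $\phi\in C_c^\infty$, testing the equation with $\phi^2/u$ gives the identity in \eqref{gsr}. Hence the integrals of $W$ over unit balls are uniformly bounded. If $r\le|y|\le r+2$, then $V(y)\ge cV(r)$ and $u(y)^{p-2}\ge u(r)^{p-2}$, so $W(y)\ge cW(r)$. Thus $W$ is bounded.

In $\{x_1>0\}$, the function $-\partial_{x_1}u\ge0$ is a supersolution of $-\Delta+1$, since $Vu^{p-1}$ is nonincreasing. The strong maximum principle gives $u'<0$. The function $g=-u'/u$ satisfies
\[
g'=g^2-\frac{N-1}rg+W-1\ge g^2-\frac{N-1}rg-1.
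\]
If $g>1+(N-1)/r$ at some point, then $g$ blows up at a finite radius, which is impossible. The remaining bounds in $(ii)$ follow from the equation and from smoothness at the origin.

The identity in \eqref{gsr} now extends to $H^1$ by density. The inequality $2|w(x)w(y)|\le w(x)^2+w(y)^2$ gives $\cC(|\phi|)\le\int W\phi^2$ for all $\phi\in L^2$, so $L+\Delta$ is bounded. The last two identities follow from the equation and its derivatives.
\end{proof}

By \eqref{gsr}, $(2-p)\|\phi\|^2\le\cB(\phi)\le\|\phi\|^2$, so $\cB$ is an equivalent inner product on $H^1$. Define $T:H^1\to H^1$ by
\[
\cB(T\phi,\psi)=\cC(\phi,\psi).
\]
This operator is nonnegative and self-adjoint for $\cB$. It commutes with $O(N)$, and it is compact by Lemma \ref{convergence}. Since $\cB(u,\psi)=(2-p)\int Wu\psi$ and $\cC(u,\psi)=\int Wu\psi=\langle u,\psi\rangle$, we have $Tu=u/(2-p)$. The $\cB$-orthogonal complement of $u$ in $H^1_r$ is the $T$-invariant space
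\[
X=\{\phi\in H^1_r~|~\langle u,\phi\rangle=0\}=\Big\{uw\in H^1_r~\Big|~\int_{\R^N}w\,d\nu=0\Big\}.
\]
We denote by $\cG(\alpha,p)$ the set of profiles for which $\cQ\ge0$ on $X$. Since $\cQ(u)<0$ and $u$ is $\cQ$-orthogonal to $X$, a profile belongs to $\cG(\alpha,p)$ if and only if $\cQ$ is not negative definite on any two-dimensional subspace of $H^1_r$.

\section{Logarithmic convexity of profiles}
In this section $u$ is an arbitrary profile.

\subsection{Proof of Theorem \ref{thm3}}
For a smooth positive radial function $f$ on $\R^N$, put $m_f=-f'/(rf)$. This is a smooth even function of $r$, and
\begin{equation}\label{m-identities}
-\frac{\Delta f}f=Nm_f+rm_f'-r^2m_f^2,\qquad fm_f'=-\Big(\frac{f'}r\Big)'+\frac{(f')^2}{rf}.
\end{equation}
Let $m=m_u$ and $y=m'$. We have to show that $y\le0$.

We shall also regard functions of $r$ as radial functions on $\R^{N+2}$. Let $\tilde\Delta=\partial_r^2+\frac{N+1}r\partial_r$, and let $\tilde I_\alpha$ be the Riesz potential operator of order $\alpha$ in $\R^{N+2}$.

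\begin{lemma}\label{heat}
We have $Vm_V=p\,\tilde I_\alpha(\rho m)$ and $Vm_V'\le p\,\tilde I_\alpha(\rho y^+)$ for $r>0$.
\end{lemma}
\begin{proof}
Let $f=e^{t\Delta}\rho$ in $\R^N$ and $d\omega=t^{\alpha/2-1}dt/\Gamma(\alpha/2)$. Then
\[
V=\int_0^\infty f\,d\omega,\qquad \tilde I_\alpha=\int_0^\infty e^{t\tilde\Delta}\,d\omega .
\]
The function $f$ is smooth up to $t=0$, positive and radially nonincreasing. Lemma \ref{basic} gives $|\nabla\rho|+|\nabla^2\rho|\le C\rho$, and hence $|\nabla f|+|\nabla^2f|\le Cf$. So the formula for $V$ may be differentiated twice under the integral sign.

The function $-f'/r$ is a bounded solution of the heat equation in $\R^{N+2}$ with initial value $p\rho m$. Hence it equals $p\,e^{t\tilde\Delta}(\rho m)$, and integration in $t$ gives the first assertion.

Put $n=m_f\ge0$. By \eqref{m-identities}, $\partial_tn=\tilde\Delta n-2rnn'-2n^2$. Differentiating in $r$, we get
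\[
\partial_tn'=\tilde\Delta n'-2rnn''-\Big(\frac{N+1}{r^2}+6n+2rn'\Big)n'.
\]
Since $f'=-rnf$ and $\partial_tf=\tilde\Delta f+2nf$, the function $G=fn'$ satisfies
\[
\partial_tG-\tilde\Delta G=-\Big(\frac{N+1}{r^2}+4n+2rn'\Big)G\qquad\text{for }r>0.
\]
It is continuous, vanishes at $r=0$, and equals $p\rho y$ at $t=0$. By \eqref{m-identities} it is bounded on bounded time intervals. Therefore $G-p\,e^{t\tilde\Delta}(\rho y^+)$ is nonpositive at $t=0$, and it is a subsolution of the heat equation wherever it is positive. The maximum principle for bounded functions gives $G\le p\,e^{t\tilde\Delta}(\rho y^+)$.

Finally, $(V')^2/V\le\int_0^\infty (f')^2/f\,d\omega$ by the Cauchy--Schwarz inequality. Using \eqref{m-identities} once more, we obtain $Vm_V'\le\int_0^\infty G\,d\omega\le p\,\tilde I_\alpha(\rho y^+)$.
\end{proof}

By \eqref{m-identities}, the equation for $u$ reads
\begin{equation}\label{W-m}
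W=1+Nm+rm'-r^2m^2 .
\end{equation}
Lemma \ref{basic} shows that $0<m\le C/(1+r)$ for $r>0$, and then that $ry$ is bounded. Define
\[
\ell g=-\tilde\Delta g+2rmg'=-\frac{(r^{N+1}u^2g')'}{r^{N+1}u^2}.
\]
Differentiating \eqref{W-m} and using $W=Vu^{p-2}$, we find
\begin{equation}\label{m-eq0}
\ell m+2m^2=-W'/r=Wm_W,\qquad m_W=m_V-(2-p)m.
\end{equation}
By Lemma \ref{heat}, this is
\begin{equation}\label{m-eq}
\ell m+2m^2+(2-p)Wm=p\,u^{p-2}\tilde I_\alpha(\rho m).
\end{equation}
Now differentiate \eqref{m-eq0}. The left side becomes $\ell y+(\frac{N+1}{r^2}+6m)y+2ry^2$, and the right side becomes $Wm_W'-rWm_W^2$. Dropping the two squares and using Lemma \ref{heat}, we get
\begin{equation}\label{y-eq}
\ell y+\Big(\frac{N+1}{r^2}+6m\Big)y+(2-p)Wy\le p\,u^{p-2}\tilde I_\alpha(\rho y^+).
\end{equation}

Let $(r_1,r_2)$ be a component of $\{y>0\}$. It is bounded, because $m>0$ and $m\to0$ at infinity. Thus $y(r_1)=y(r_2)=0$ and $y'(r_1)\ge0\ge y'(r_2)$, so that
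\[
\int_{r_1}^{r_2}(m\,\ell y-y\,\ell m)\,u^2r^{N+1}dr=-\Big[r^{N+1}u^2my'\Big]_{r_1}^{r_2}\ge0 .
\]
Multiply \eqref{y-eq} by $m$ and \eqref{m-eq} by $y$, subtract, and integrate over $(r_1,r_2)$ against $u^2r^{N+1}dr$. Summing over all components gives
\[
\int_0^\infty\Big(\frac{N+1}{r^2}+4m\Big)my^+u^2r^{N+1}dr
\le p\int_0^\infty\Big(\rho m\,\tilde I_\alpha(\rho y^+)-\rho y^+\tilde I_\alpha(\rho m)\Big)r^{N+1}dr .
\]
The two terms on the right have the same integral, by the symmetry of $\tilde I_\alpha$. This integral is finite, since
\[
p\rho y^+\tilde I_\alpha(\rho m)r^{N+1}=\rho y^+|V'|r^N\le C\rho r^{N-1}.
\]
Hence the right side vanishes and $y^+\equiv0$. Theorem \ref{thm3} is proved.

\subsection{Two sign lemmas}
The first lemma replaces the monotonicity of $W$.

\begin{lemma}\label{sign}
Let $\phi=uw\in X\setminus\{0\}$, and suppose that $w^+$ is nonincreasing. Then $\int_{\R^N}u\phi\,dx<0$.
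\end{lemma}
\begin{proof}
Since $\int w\,d\nu=0$, there is $R\in(0,\infty)$ such that $w>0$ on $(0,R)$ and $w\le0$ on $[R,\infty)$. Put
\[
k=\min\Big\{m(R),\frac N{2R^2}\Big\}>0,\qquad \gamma=Nk-R^2k^2=\max_{0\le t\le m(R)}(Nt-R^2t^2)>0 .
\]
By \eqref{W-m} and Theorem \ref{thm3},
\begin{equation}\label{outer}
W(r)-1\le Nm(r)-R^2m(r)^2\le\gamma\qquad\text{for }r\ge R.
\end{equation}
Let $0<t\le R$. Using $|\nabla u|^2\ge-k\,x\cdot\nabla(u^2)-k^2r^2u^2$ and $m(t)\ge k$, we obtain
\begin{equation}\label{inner}
\begin{aligned}
\int_{B_t}(W-1)u^2&=\int_{B_t}|\nabla u|^2+t\,m(t)\int_{\partial B_t}u^2\\
&\ge\int_{B_t}(Nk-k^2r^2)u^2+t\,(m(t)-k)\int_{\partial B_t}u^2>\gamma\int_{B_t}u^2 .
\end{aligned}
\end{equation}
The superlevel sets of $w^+$ are balls of radius at most $R$. So \eqref{inner} gives $\int_{B_R}(W-1-\gamma)u^2w>0$, while \eqref{outer} gives $(W-1-\gamma)u^2w\ge0$ outside $B_R$. Hence $(1+\gamma)\int u^2w\,dx<\int w\,d\nu=0$.
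\end{proof}

The second lemma concerns the dilation mode; compare the cumulative Riesz identity of \cite{XZZ}. Set
\[
\kappa=\frac{N+\alpha}{2p},\qquad b=\kappa-\frac{N-2}2,\qquad \zeta=x\cdot\nabla u+\kappa u,\qquad Y=x\cdot\nabla V+\frac{N-\alpha}2V.
\]
Condition \eqref{range} says exactly that $0<b<1$.

\begin{lemma}\label{dilation}
We have $\zeta\in H^2(\R^N)$, $L\zeta=2bWu-2u$ and $\int_{\R^N}u^2\,dx=b\|u\|^2$. If $uw\in H^1_r$ and $w$ is nonincreasing, then
\begin{equation}\label{virial}
p\,\cC(uw,\zeta)=\int_{\R^N}\rho Yw\,dx\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
By Theorem \ref{thm3}, $\log\frac{u(0)}{u(r)}=\int_0^rsm(s)\,ds\ge\frac12r^2m(r)$. Also $u^{2-p}=V/W\ge c(1+r)^{\alpha-N}$. Hence $|x\cdot\nabla u|\le Cu\log(2+r)$, and $\zeta\in L^2$.

Differentiating $V(\lambda x)=\lambda^\alpha\big(I_\alpha*\rho(\lambda\,\cdot)\big)(x)$ at $\lambda=1$ gives $x\cdot\nabla V=\alpha V+I_\alpha*(x\cdot\nabla\rho)$. This means that $Y=p\,I_\alpha*(u^{p-1}\zeta)$, which proves the equality in \eqref{virial}. Applying $x\cdot\nabla$ to the equation, we get $L(x\cdot\nabla u)=(2+\alpha)Wu-2u$. Hence $L\zeta=2bWu-2u$. In particular $\Delta\zeta\in L^2$, so $\zeta\in H^2$.

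Let $\chi$ be radial, Lipschitz, nonincreasing and constant for large $r$. Symmetrizing the double integral $\int\chi\rho\,x\cdot\nabla V$ gives
\[
\int_{\R^N}\rho Y\chi\,dx=-\frac{N-\alpha}4\iint I_\alpha(x-z)\rho(x)\rho(z)\frac{(\chi(x)-\chi(z))(|x|^2-|z|^2)}{|x-z|^2}\,dx\,dz\ge0 .
\]
To justify this, first replace $|x|^{\alpha-N}$ by $(|x|^2+\ep)^{(\alpha-N)/2}$ and then let $\ep\to0$. Dominated convergence applies because $x\chi(x)$ is Lipschitz and $|x|\rho V\in L^1$.

It follows that $\int_{\R^N}\rho Y=0$ and $\int_{B_R}\rho Y\ge0$ for all $R$. The layer cake formula now gives the inequality in \eqref{virial}. Finally,
\[
2b\|u\|^2-2\int_{\R^N}u^2=\cQ(\zeta,u)=-(2p-2)\,\cC(u,\zeta)=-\frac{2p-2}p\int_{\R^N}\rho Y=0 . \qedhere
\]
\end{proof}

Combining the two lemmas, we see that
\begin{equation}\label{key}
\cQ(\phi,\zeta)=-2\int_{\R^N}u\phi\,dx>0\quad\text{if }\phi\in X\setminus\{0\}\text{ and }(\phi/u)^+\text{ is nonincreasing.}
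\end{equation}

\section{Positivity of the radial second variation}
This section is devoted to the following result.

\begin{prop}\label{radial}
Let $u$ be a profile. Assume that either $\alpha\ge2$ or $u\in\cG(\alpha,p)$. Then $\cQ(\phi)>0$ for every $\phi\in X\setminus\{0\}$.
\end{prop}

In both cases we suppose that the conclusion fails and construct a function that violates \eqref{key}.

\subsection{Positivity for $\alpha\ge2$}
The use of total positivity here follows \cite{XZZ}. Let $M$ be the closed cone of all $uw\in X$ with $w$ nonincreasing. We claim that $T(M)\subset M$.

Let $uw\in M$ and $Pw=V^{-1}I_\alpha*(\rho w)$. The integral converges for each $r>0$, since $K(r,\cdot)\le C_rV$ and $w\in L^1(\nu)$. For $r_1<r_2$, the quantity $V(r_1)V(r_2)\big(Pw(r_1)-Pw(r_2)\big)$ equals
\[
\iint_{|x|<|z|}\big[K(r_1,|x|)K(r_2,|z|)-K(r_1,|z|)K(r_2,|x|)\big]\big(w(x)-w(z)\big)\rho(x)\rho(z)\,dx\,dz .
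\]
So $Pw$ is nonincreasing by Lemma \ref{kernel-lemma}$(i)$. Write $T(uw)=u\tilde w$. By \eqref{gsr},
\[
\int_{\R^N}u^2\nabla\tilde w\cdot\nabla\chi\,dx+\int_{\R^N}\big((2-p)\tilde w-Pw\big)\chi\,d\nu=0\qquad\text{whenever }u\chi\in H^1.
\]
Letting $\chi$ approximate $\one_{B_r}$, we obtain
\[
F(r):=|\partial B_r|\,u(r)^2\tilde w'(r)=\int_{B_r}\big((2-p)\tilde w-Pw\big)\,d\nu .
\]
Thus $F(0)=0$, and the choice $\chi=1$ gives $F(\infty)=0$. On a component of $\{F>0\}$, the integrand is increasing and has integral zero. This forces $F\le0$ on that component, which is absurd. Hence $\tilde w'\le0$, and the claim is proved.

Suppose that the proposition fails. Then the largest eigenvalue $\Lambda$ of $T$ on $X$ satisfies $\Lambda\ge1/p$. Every radial $w\in C_c^\infty$ is a difference of two nonincreasing Lipschitz functions with compact support, so the span of $M$ is dense in $X$. Choose $\phi_0\in M$ whose projection $\phi$ onto the eigenspace of $\Lambda$ is nonzero. Then $\phi=\lim_{n\to\infty}\Lambda^{-n}T^n\phi_0\in M$. By \eqref{virial},
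\[
\cQ(\phi,\zeta)=(\Lambda^{-1}-p)\,\cC(\phi,\zeta)\le0 ,
\]
which contradicts \eqref{key}.

\subsection{Positivity for $\alpha<2$}
For $0<R\le\infty$ and $0\le\tau\le p$, put
\[
E_{R,\tau}(w)=\int_{B_R}u^2|\nabla w|^2dx+\frac\tau2\iint_{B_R\times B_R}I_\alpha(x-z)\rho(x)\rho(z)\big(w(x)-w(z)\big)^2dx\,dz .
\]
By \eqref{gsr},
\begin{equation}\label{Q-E}
\cQ(uw)=E_{\infty,p}(w)-(2p-2)\int_{\R^N}w^2d\nu .
\end{equation}
For $R<\infty$, the form $E_{R,\tau}$ on $H^1_r(B_R)$ has discrete spectrum relative to $L^2(B_R,\nu)$. Its first eigenvalue is $0$, and the corresponding eigenfunctions are the constants. Let $\mu(R,\tau)>0$ be the second eigenvalue. We extend functions on $B_R$ by zero and put $V_R=I_\alpha*(\rho\one_{B_R})$. A second eigenfunction satisfies $\int w\,d\nu=0$, $w'(R)=0$ and
\begin{equation}\label{eigen}
\rho^{-1}\operatorname{div}(u^2\nabla w)=\tau\big(V_Rw-I_\alpha*(\rho w)\big)-\mu(R,\tau)Vw\qquad\text{in }B_R .
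\end{equation}

\begin{lemma}[Oscillation]\label{oscillation}
Let $\alpha<2$, $R<\infty$ and $0\le\tau\le p$. Then $\mu(R,\tau)$ is simple, and it has an eigenfunction $w$ such that $w^+$ is nonincreasing.
\end{lemma}
\begin{proof}
Write $\mu=\mu(R,\tau)$. It is continuous in $\tau$ by the min-max principle. Let $\Sigma_\tau$ be the unit sphere of its eigenspace in $L^2(B_R,\nu)$. Convolution with $I_\alpha$ is bounded on each $L^q(B_R)$, and it maps $L^\infty(B_R)$ into a H\"older space. By elliptic regularity for the Neumann problem, the sets $\Sigma_\tau$ are uniformly bounded in $C^{2,\delta}(\overline{B_R})$ for some $\delta>0$. So if $\tau_j\to\tau$ and $w_j\in\Sigma_{\tau_j}$, then a subsequence converges in $C^2(\overline{B_R})$ to an element of $\Sigma_\tau$.

Among radial functions in $C^2(\overline{B_R})$, let $\cS$ be the closed set of those for which $w^+$ is nonincreasing. Let $\cS^\circ\subset\cS$ be the open set of those for which, with some $r_0\in(0,R)$,
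\[
w''(0)<0,\qquad w'<0\ \text{ on }(0,r_0],\qquad w(r_0)=0,\qquad w<0\ \text{ on }(r_0,R].
\]
The main point is that
\begin{equation}\label{strict}
\Sigma_\tau\cap\cS\subset\cS^\circ .
\end{equation}

\emph{Step 1: the case $\tau=0$.} By Sturm--Liouville theory, $\mu$ is simple, and its eigenfunction has exactly one zero and can be normalized by $w(0)>0$. Then $|\partial B_r|u^2w'=-\mu\int_{B_r}w\,d\nu<0$ for $0<r<R$, and $w''(0)<0$. So $w\in\cS^\circ$, and \eqref{strict} holds.

In Steps 2 and 3 we let $\tau>0$ and $w\in\Sigma_\tau\cap\cS$. As $w$ takes both signs, it has a first zero $r_0\in(0,R)$. It is nonincreasing on $[0,r_0]$ and nonpositive on $[r_0,R]$, and it is negative on some interval $[s_1,s_2]\subset(r_0,R)$.

\emph{Step 2: $w''(0)<0$ and $w'<0$ on $(0,r_0]$.} Otherwise there is $t\in[0,r_0]$ with $w'(t)=w''(t)=0$, because $w$ has no strict local extremum in $(0,r_0]$. Put $f=\rho\,(w-w(t))\one_{B_R}$. Then $f\ge0$ on $[0,t]$, $f\le0$ on $[t,R]$, and $f(r)=o((r-t)^2)$ as $r\to t$.

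For $r$ slightly larger than $t$, consider
\[
(I_\alpha*f)(r)-(I_\alpha*f)(t)=\int_{B_R}\big(K(r,|z|)-K(t,|z|)\big)f(z)\,dz .
\]
By Lemma \ref{kernel-lemma}$(ii)$, the integrand is nonpositive for $|z|<t$ and for $|z|>r$. By \eqref{kernel-growth}, the region $s_1\le|z|\le s_2$ contributes at most $-c(r^2-t^2)$, where $c>0$. The region $t<|z|<r$ contributes $o((r-t)^2)$.

Let $g$ be the left side of \eqref{eigen}. Then $g(t)=0$, and \eqref{eigen} gives
\[
\begin{aligned}
g(r)={}&\big(\tau V_R(r)-\mu V(r)\big)\big(w(r)-w(t)\big)+\mu\big(V(t)-V(r)\big)w(t)\\
&-\tau\big((I_\alpha*f)(r)-(I_\alpha*f)(t)\big)\\
\ge{}&\tau c(r^2-t^2)-o((r-t)^2)>0 .
\end{aligned}
\]
Here we used that $w(t)\ge0$ and that $V$ is nonincreasing. Hence $w'>0$ just to the right of $t$, which contradicts $w\le w(t)$ on $[t,R]$.

\emph{Step 3: $w<0$ on $(r_0,R]$.} Suppose that $w(r_1)=0$ for some $r_1\in(r_0,R]$. Then $w'(r_1)=0$ and $w''(r_1)\le0$, so \eqref{eigen} gives $(I_\alpha*(\rho w))(r_1)\ge0$. Write $w=w_0-w_1-w_2$, where $w_0,w_1,w_2\in H^1_r(B_R)$ are the restrictions of $|w|$ to $[0,r_0]$, $[r_0,r_1]$ and $[r_1,R]$. By Step 2, $w_1\ne0$. Put
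\[
\psi_i=\big(I_\alpha*(\rho w_i)\big)(r_1),\qquad d_{ik}=D_\alpha(\rho w_i,\rho w_k).
\]
Then $\psi_0\ge\psi_1+\psi_2$.

If $w_2=0$, then $\int w_0\,d\nu=\int w_1\,d\nu$. Since $K(r_1,s)/V(s)$ is strictly increasing for $s<r_1$, this gives $\psi_0<\psi_1$, a contradiction.

So $w_2\ne0$, and all $d_{ik}$ are positive. Take $r=r_1$ in \eqref{four-point} and integrate each variable $s_i$ against $\rho w_i$. We get $\psi_0d_{12}<d_{01}\psi_2$ and $\psi_0d_{12}\le d_{02}\psi_1$. Therefore
\begin{equation}\label{harmonic}
\frac{d_{12}}{d_{01}}+\frac{d_{12}}{d_{02}}<\frac{\psi_1+\psi_2}{\psi_0}\le1 .
\end{equation}
Let $q$ be the bilinear form associated with $E_{R,\tau}(v)-\mu\int v^2d\nu$. We have $q(w_i,w_k)=-\tau d_{ik}$ for $i\ne k$, and $q(w,w_1)=q(w,w_2)=0$. Thus the matrix of $q$ in the basis $w_1,w_2$ is
\[
\tau\begin{pmatrix}d_{12}-d_{01}&-d_{12}\\-d_{12}&d_{12}-d_{02}\end{pmatrix}.
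\]
By \eqref{harmonic}, its diagonal entries are negative and its determinant is positive. So $q$ is negative definite on a two-dimensional space. This is impossible, because $\mu$ is the second eigenvalue. We have proved \eqref{strict}.

\emph{Step 4: continuation in $\tau$.} Let $\mathcal T$ be the set of $\tau\in[0,p]$ for which $\Sigma_\tau\cap\cS\ne\emptyset$. It contains $0$ by Step 1, and it is closed by compactness.

Let $\tau\in\mathcal T$. By \eqref{strict}, the set $\Sigma_\tau\cap\cS$ is open and closed in $\Sigma_\tau$, and it contains no pair $\pm w$. So $\Sigma_\tau$ is disconnected, which means that $\Sigma_\tau=\{\pm w\}$ with $w\in\cS^\circ$. Compactness and the openness of $\cS^\circ$ show that all nearby $\tau$ belong to $\mathcal T$. Hence $\mathcal T=[0,p]$.
\end{proof}

We can now finish the proof of Proposition \ref{radial}. Let $\alpha<2$ and $u\in\cG(\alpha,p)$, and suppose that $\cQ(uv)=0$ for some $uv\in X\setminus\{0\}$. By the min-max principle and \eqref{Q-E},
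\[
\mu(R,p)\le\frac{E_{\infty,p}(v)}{\min_{c\in\R}\int_{B_R}(v-c)^2d\nu}\longrightarrow2p-2\qquad\text{as }R\to\infty .
\]
Along a sequence $R\to\infty$ we thus have $\mu(R,p)\to\mu\le2p-2$. Let $w_R$ be the eigenfunction given by Lemma \ref{oscillation} for $\tau=p$, normalized by $\int w_R^2\,d\nu=1$, and let $\phi_R=uw_R$. Integration by parts gives
\[
\|\phi_R\|_{H^1(B_R)}^2=\int_{B_R}u^2|\nabla w_R|^2+1+\int_{\partial B_R}uu'w_R^2\le\mu(R,p)+1 .
\]
The Sobolev constants of $B_R$ are uniform for $R\ge1$, so $\phi_R$ is bounded in $L^q(\R^N)$ for $2<q<2^*$. Along a subsequence, $\phi_R\to\phi=uw\in H^1_r$ almost everywhere and weakly in $H^1_{\rm loc}$, and $w_R\rightharpoonup w$ in $L^2(\nu)$. Hence $\phi\in X$ and $w^+$ is nonincreasing. Moreover, $\cC(\phi_R)\to\cC(\phi)$ by Lemma \ref{convergence}.

Since $\rho\le Cr^{-Np}$, we have $0\le V-V_R\le CR^{\alpha-Np}$ on $B_R$, whereas $V\ge cR^{\alpha-N}$ there. So $\inf_{B_R}V_R/V\to1$. From
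\[
\mu(R,p)=E_{R,p}(w_R)\ge p\int_{B_R}V_R\rho w_R^2\,dx-p\,\cC(\phi_R)
\]
we obtain $p\,\cC(\phi)\ge p-\mu\ge2-p>0$. Thus $\phi\ne0$.

Passing to the limit in \eqref{eigen} gives $L\phi=(\mu-2p+2)W\phi$. Since $\cQ(\phi)\ge0$, we must have $\mu=2p-2$. Then $\cQ(\phi,\zeta)=0$, which contradicts \eqref{key}. Proposition \ref{radial} is proved.

\section{Uniqueness of ground states}
We shall show that $\cG(\alpha,p)$ is a single point by continuation to $\alpha=0$. Since $J_\alpha$ is not of class $C^2$ when $p<2$, we use compactness and local maximization in place of the implicit function theorem.

\begin{lemma}\label{compact}
Let $(\alpha_j,p_j)\in\Pi_+$ converge to $(\alpha,p)\in\Pi$, and let $u_j\in\cG(\alpha_j,p_j)$. Then a subsequence converges in $H^1$ to a profile $u$ for $(\alpha,p)$. If $\alpha>0$, then $u\in\cG(\alpha,p)$.
\end{lemma}
\begin{proof}
We first estimate an arbitrary profile $u$ with parameters in $\Pi_+$. Let $R\ge1$. By Lemma \ref{basic}, $|\nabla u|\le Nu$ outside $B_1$. Since $u$ is nonincreasing,
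\begin{equation}\label{tail}
\int_{|x|>R}|\nabla u|^2\le\frac N2\left(\int_{\partial B_R}u^2+(N-1)\int_{|x|>R}\frac{u^2}{|x|}\right)\le\frac{N^2}{2R}\|u\|^2 .
\end{equation}
Let $\chi$ be smooth, radial and nonincreasing, with $\chi=1$ on $B_R$ and $\chi=0$ outside $B_{2R}$. Testing the equation with $\chi\zeta$ gives
\begin{multline*}
b\int\chi|\nabla u|^2-(1-b)\int\chi u^2+\int\Big(\zeta\nabla u\cdot\nabla\chi-\frac12(x\cdot\nabla\chi)(|\nabla u|^2+u^2)\Big)\\
=-\frac1p\int(x\cdot\nabla\chi)Wu^2-\frac1p\int\rho Y\chi .
\end{multline*}
The last integral is nonnegative by \eqref{virial}, and $\int(x\cdot\nabla\chi)Wu^2=\langle u,(x\cdot\nabla\chi)u\rangle$. On the support of $\nabla\chi$ we have $|\nabla u|\le Nu$. Hence $b\int_{B_R}|\nabla u|^2\le C(N,R)\int_{B_{2R}}u^2$. Together with \eqref{tail} and Lemma \ref{dilation}, this yields
\[
(1-b)\|u\|^2=\int_{\R^N}|\nabla u|^2\le\frac{C(N,R)}b\int_{B_{2R}}u^2+\frac{N^2}{2R}\|u\|^2 .
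\]

Apply this to $u_j$ with a large fixed $R$. The numbers $b_j$ stay away from $0$ and $1$, so a subsequence of $v_j=u_j/\|u_j\|$ converges weakly and almost everywhere to some $v\ne0$. By Lemma \ref{convergence},
\[
\|u_j\|^{2-2p_j}=D_{\alpha_j}(v_j^{p_j},v_j^{p_j})\to D_\alpha(v^p,v^p)\in(0,\infty).
\]
Thus $u_j\rightharpoonup u$, where $u$ is a positive multiple of $v$. By Lemma \ref{convergence} again, $u$ solves the limit equation, and $\|u_j\|^2=D_{\alpha_j}(u_j^{p_j},u_j^{p_j})\to\|u\|^2$. So the convergence is strong, and $u$ is a profile by the strong maximum principle.

By monotonicity, the $u_j$ are uniformly bounded away from zero on compact sets. If $\alpha>0$, Lemma \ref{convergence} therefore shows that the forms $\cQ_j$ of $u_j$ converge to $\cQ$ on $C_c^\infty\times C_c^\infty$. If $u\notin\cG(\alpha,p)$, then by density $\cQ$ is negative definite on a two-dimensional space of radial test functions. The same then holds for $\cQ_j$ with $j$ large, a contradiction.
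\end{proof}

The first estimate in the next proof is adapted from the moving plane argument of \cite{FLZ}.

\begin{lemma}\label{local-unique}
In the situation of Lemma \ref{compact}, let $u_j,v_j\in\cG(\alpha_j,p_j)$ converge in $H^1$ to the same profile $u$. Then $u_j=v_j$ for large $j$.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, $\phi_j=(u_j-v_j)/\|u_j-v_j\|$ converges weakly and almost everywhere to some $\phi\in H^1_r$. Let $V_j,W_j$ and $\hat V_j,\hat W_j$ be the potentials of $u_j$ and $v_j$, and put $z_j=u_j+v_j$. On $\{u_j>v_j\}$, concavity of $t^{p_j-1}$ gives
\[
V_ju_j^{p_j-1}-\hat V_jv_j^{p_j-1}\le(p_j-1)\hat W_j(u_j-v_j)+|V_j-\hat V_j|z_j^{p_j-1}.
\]
A symmetric inequality holds on $\{u_j<v_j\}$. Test the difference of the two equations with $\phi_j$, and apply \eqref{gsr} to $\phi_j^+$ and $\phi_j^-$. This gives
\[
1\le(p_j-1)+p_jD_{\alpha_j}\big(z_j^{p_j-1}|\phi_j|,\,z_j^{p_j-1}|\phi_j|\big).
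\]
Since $p<2$, Lemma \ref{convergence} shows that $\phi\ne0$.

For $\psi\in C_c^\infty$ we have
\[
\langle\phi_j,\psi\rangle=D_{\alpha_j}(a_j\phi_j,u_j^{p_j-1}\psi)+D_{\alpha_j}(v_j^{p_j},c_j\phi_j\psi),
\]
where $a_j$ and $c_j$ are the difference quotients of $t^{p_j}$ and $t^{p_j-1}$ between $u_j$ and $v_j$. Here $0\le a_j\le2z_j^{p_j-1}$, and $c_j$ is uniformly bounded on the support of $\psi$. Also $a_j\to pu^{p-1}$ and $c_j\to(p-1)u^{p-2}$ almost everywhere, along a subsequence. By Lemma \ref{convergence}, $L\phi=0$.

If $\alpha=0$, this contradicts Proposition \ref{kwong}. If $\alpha>0$, then $\cQ(\phi,u)=0$ gives $\phi\in X$, which contradicts Proposition \ref{radial}.
\end{proof}

Let $\cK$ be the set of nonnegative, radial, nonincreasing functions $v$ with $\|v\|\le1$. With the weak topology of $H^1$, it is a compact metrizable space. By Lemma \ref{convergence}, the functional
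\[
\Psi_{\alpha,p}(v)=D_\alpha(|v|^p,|v|^p)
\]
is jointly continuous on $\Pi\times\cK$. The treatment of the remainder in part $(ii)$ below is related to the Bregman argument in \cite{XZZ}.

\begin{lemma}\label{local-max}
\begin{enumerate}[$(i)$]
\item If $v\ne0$ is a local maximizer of $\Psi_{\alpha,p}$ on $\cK$, then $\|v\|=1$, and a positive multiple of $v$ belongs to $\cG(\alpha,p)$.
\item If $u\in\cG(\alpha,p)$, then $u/\|u\|$ is a strict local maximizer of $\Psi_{\alpha,p}$ on $\cK$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Psi=\Psi_{\alpha,p}$. In $(i)$, homogeneity gives $\|v\|=1$. Let $\|\psi\|=1$ with $\psi$ close to $v$ in $H^1$. The symmetric decreasing rearrangement $|\psi|^*$ belongs to $\cK$, and it is close to $v$ in $L^2$, hence in $\cK$. The Riesz rearrangement inequality gives $\Psi(\psi)\le\Psi(|\psi|^*)\le\Psi(v)$. So $v$ is a local maximizer of $\Psi(\psi)/\|\psi\|^{2p}$ in $H^1$, and a positive multiple $u$ of $v$ is a profile.

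For $\phi\in X\cap C_c^\infty$, Taylor's formula gives
\[
\frac{\Psi(u+t\phi)}{\|u+t\phi\|^{2p}}=\frac{\|u\|^2-p\,t^2\cQ(\phi)+o(t^2)}{\|u\|^{2p}} .
\]
Thus $\cQ(\phi)\ge0$. Such $\phi$ are dense in $X$, which proves $(i)$.

Suppose that $(ii)$ fails. Then there are nonnegative, radial, nonincreasing functions $v_j\ne u$ with $v_j\rightharpoonup u$, $\|v_j\|\le\|u\|$ and $\Psi(v_j)\ge\Psi(u)$. The convergence is therefore strong. Write $v_j=u+d_j\phi_j$ with $\|\phi_j\|=1$ and $0<d_j\to0$. We may assume that $\phi_j\to\phi$ weakly and almost everywhere. Put
\[
f_j=v_j^p-u^p=p\,d_ju^{p-1}\phi_j+d_j^2e_j .
\]
For $t\ge-1$ we have $1+pt\le(1+t)^p\le(1+t)(1+(p-1)t)$. Hence
\begin{equation}\label{remainder}
0\le e_j\le(p-1)u^{p-2}\phi_j^2,\qquad e_j\to\frac{p(p-1)}2u^{p-2}\phi^2\quad\text{almost everywhere.}
\end{equation}
The inequalities $\|v_j\|\le\|u\|$ and $\Psi(v_j)\ge\Psi(u)$ give
\begin{equation}\label{two-sided}
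p\le-\frac{2p}{d_j}\langle u,\phi_j\rangle\le2\int_{\R^N}Ve_j\,dx+d_j^{-2}D_\alpha(f_j,f_j).
\end{equation}
The last term tends to $p^2\cC(\phi)$ by Lemma \ref{convergence}. By \eqref{gsr} and \eqref{remainder}, the right side is bounded. Hence $\langle u,\phi\rangle=0$, that is, $\phi\in X$.

Applying \eqref{gsr} to $\phi_j-\phi$, we get
\[
\limsup_{j\to\infty}\int W\phi_j^2\le\int W\phi^2+1-\|\phi\|^2 .
\]
Fatou's lemma for the nonnegative functions $(p-1)W\phi_j^2-Ve_j$ then yields
\[
\limsup_{j\to\infty}\,2\int Ve_j\le p(p-1)\int W\phi^2+2(p-1)\big(1-\|\phi\|^2\big).
\]
Inserting this into \eqref{two-sided}, we arrive at
\[
p\,\cQ(\phi)+(2-p)\big(1-\|\phi\|^2\big)\le0 .
\]
Since $\|\phi\|\le1$ and $p<2$, this contradicts Proposition \ref{radial}.
\end{proof}

\begin{prop}\label{unique}
For every $(\alpha,p)\in\Pi_+$, the set $\cG(\alpha,p)$ consists of one function $U$. Every ground state equals $\pm U(\cdot-x_0)$ for some $x_0\in\R^N$.
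\end{prop}
\begin{proof}
By Proposition \ref{known} and Lemma \ref{local-max}$(i)$, ground states exist and belong to $\cG(\alpha,p)$ up to sign and translation. It remains to show that the set
\[
\mathcal A=\{(\alpha,p)\in\Pi_+~|~\cG(\alpha,p)\text{ has at least two elements}\}
\]
is empty.

At a point of $\mathcal A$, Lemma \ref{local-max}$(ii)$ gives two distinct strict local maximizers on $\cK$. Choose disjoint compact neighborhoods of them, not containing $0$, in which they are the only maximizers. By joint continuity, for nearby parameters the maximum over each neighborhood is attained in its interior. Lemma \ref{local-max}$(i)$ then gives two distinct elements of $\cG$. So $\mathcal A$ is open.

By Lemmas \ref{compact} and \ref{local-unique}, $\mathcal A$ is also closed in $\Pi_+$. If $\mathcal A$ were nonempty, it would be all of the convex set $\Pi_+$. It would then contain a sequence converging to a point $(0,p)\in\Pi$. By Lemma \ref{compact} and Proposition \ref{kwong}, the two corresponding sequences of distinct profiles would have the same limit. This contradicts Lemma \ref{local-unique}.
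\end{proof}

Now let $u$ be any positive solution of \eqref{main-eq}. By Proposition \ref{symmetry}, we may assume that it is a profile. If its Morse index is one, then $u\in\cG(\alpha,p)$ by the characterization at the end of Section 2. If $\alpha\ge2$, then $u\in\cG(\alpha,p)$ by Proposition \ref{radial}. In either case $u=U$. This proves Theorem \ref{thm2} and the uniqueness statements of Theorem \ref{thm1}.

\section{Nondegeneracy of ground states}
It remains to treat nonradial perturbations of $u=U$. We use the usual Perron--Frobenius argument, with reflections in place of spherical harmonics; compare \cite{Lenzmann,FW}.

\begin{lemma}\label{odd}
Let $e$ be a unit vector, and let $\sigma$ be the reflection in the hyperplane $e^\perp$. If $\phi\in H^1$ and $\phi\circ\sigma=-\phi$, then $\cQ(\phi)\ge0$. Equality holds only if $\phi$ is a multiple of $\partial_eu$.
\end{lemma}
\begin{proof}
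Let $H=\{x\cdot e>0\}$ and $v=-\partial_eu$. By Lemma \ref{basic}, $v>0$ in $H$ and $Lv=0$. Suppose first that $\phi|_H\in C_c^\infty(H)$, and put $\eta=\phi/v$ and $f=u^{p-1}v$. Subtracting $\cQ(v,\eta^2v)=0$ from $\cQ(\phi)$ gives
\begin{multline*}
\cQ(\phi)=2\int_Hv^2|\nabla\eta|^2dx\\
+p\iint_{H\times H}\big(I_\alpha(x-z)-I_\alpha(x-\sigma z)\big)f(x)f(z)\big(\eta(x)-\eta(z)\big)^2dx\,dz .
\end{multline*}
The kernel in the double integral is positive, so $\cQ(\phi)\ge2\int_Hv^2|\nabla(\phi/v)|^2dx$. By density and Fatou's lemma, this inequality holds for every odd $\phi\in H^1$. Both assertions follow.
\end{proof}

Since $\cQ(\phi,\psi)=\cB(\phi-pT\phi,\psi)$, the Morse index of $u$ is the number of eigenvalues of $T$ above $1/p$, counted with multiplicity. By Lemma \ref{basic}, every $L^2$ solution of $L\phi=0$ belongs to $H^2$. So the kernel of $L$ is the eigenspace of $T$ for the eigenvalue $1/p$. It contains $Z=\operatorname{span}\{\partial_{x_1}u,\dots,\partial_{x_N}u\}$.

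Let $\phi$ be an eigenfunction of $T$ with eigenvalue at least $1/p$, and assume that $\phi$ is $\cB$-orthogonal to $Z$. For every reflection $\sigma$, the function $\phi-\phi\circ\sigma$ is odd and lies in the same eigenspace, so $\cQ(\phi-\phi\circ\sigma)\le0$. By Lemma \ref{odd} it belongs to $Z$. It is also $\cB$-orthogonal to $Z$, and therefore it vanishes. Thus $\phi$ is radial.

By Proposition \ref{radial}, all eigenvalues of $T$ on $X$ are below $1/p$. Hence $\phi$ is a multiple of $u$, whose eigenvalue is $1/(2-p)>1/p$. It follows that $\ker L=Z$ and that the Morse index of $u$ is one. Theorem \ref{thm1} is proved.

\end{document}
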